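\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
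\newcommand{\bG}{\mathbf{G}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Mod}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\title[Dieudonn\'e theory with coefficients]{Dieudonn\'e theory with coefficients and flatness of naive local models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the scheme of square matrices annihilated by a monic polynomial is flat over any base ring. More generally, the naive local model for a ramified Weil restriction of $\GL_n$, at maximal level, becomes flat when the determinant condition is dropped. We deduce that the deformation ring of a $p$-divisible group with an action of a $p$-adic ring of integers is flat and reduced, and that Breuil--Kisin modules with coefficients, of any rank and height, lift to characteristic zero. If $K/\QQ_p$ has ramification index $e<p-1$, every finite flat representation $\Gal_K\to\GL_n(A)$ lifts to a Barsotti--Tate representation of the same rank. Hence the flat deformation rings of $\Gal_K$ are $p$-torsion free and reduced in every dimension. This can fail when $e=p-1$.
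\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$. Dieudonn\'e theory translates questions about $p$-divisible groups and finite flat commutative group schemes into linear algebra. Over the ring of integers of a $p$-adic field, the translation uses Breuil--Kisin modules \cite{Ki06}, \cite{Kim}, \cite{Lau}, \cite{Liu}. Over quasisyntomic rings, it is due to Ansch\"utz--Le Bras \cite{ALB} for $p$-divisible groups and to Mondal \cite{Mon} for finite group schemes. The latter paper uses prismatic $F$-gauges and also recovers the associated Galois representations. General $p$-adic bases are treated in \cite{GM} and \cite{MM}.

Both \cite{Mon} and \cite{MM} rely on Raynaud's theorem that a finite flat group scheme is locally the kernel of an isogeny. Thus every torsion object is a quotient of a torsion free one. In applications, however, the objects carry an action of a ring: the coefficient ring of a Galois representation, or the endomorphism ring in a moduli problem. Raynaud's theorem preserves neither freeness over such a ring nor the rank. Whether torsion objects with this structure come from characteristic zero is the question of whether their moduli space is \emph{flat} over $\ZZ_p$.

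Rapoport and Zink \cite{RZ} conjectured that their moduli spaces are flat. Pappas \cite{Pap} and Pappas--Rapoport \cite{PR03} showed that this fails in the presence of ramification. The usual remedy, both for Shimura varieties and for Galois deformations \cite{Ki09}, is to add conditions or to pass to the flat closure. In this paper we show that flatness can instead be restored by removing a condition. The relevant scheme is the following.

\begin{definition}\label{defM}
Let $R$ be a ring, let $f\in R[t]$ be monic of degree $d\ge1$, and let $n,r\ge 0$. We write $\Mod_f^{n,r}$ for the projective $R$-scheme whose points in an $R$-algebra $R'$ are the quotient $R'[t]$-modules
\[
(R'[t]/f)^{n}\twoheadrightarrow \cQ
\]
that are locally free of rank $r$ over $R'$.
\end{definition}

Suppose that $\ZZ_p[t]/f=\cO_F$ for a finite extension $F/\QQ_p$. The geometric generic fibre of $\Mod_f^{n,r}$ is a disjoint union of products of Grassmannians, indexed by the \emph{signatures} $\mu\in\{0,\dots,n\}^d$ with sum $r$. The naive local model of \cite{RZ} is cut out in $\Mod_f^{n,r}$ by the determinant condition for one $\mu$. For totally ramified $F$, it is not flat if two entries of $\mu$ differ by more than one \cite{PR03}. Our main result is the following.

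\begin{theorem}\label{main}
For all $R$, $f$, $n$ and $r$, the scheme $\Mod_f^{n,r}$ is flat over $R$.
\end{theorem}

\begin{corollary}\label{matrices}
The scheme of $r\times r$ matrices $X$ with $f(X)=0$ is flat over $R$. It is reduced if $R$ is a domain and $f$ is separable over its fraction field. In particular, the scheme $\Hom(\ZZ/N,\GL_r)$ is flat over $\ZZ$ and reduced for all $N\geq 1$ and $r$.
\end{corollary}

The components of the generic fibre usually have different dimensions. The smaller ones survive in the special fibre through its nonreduced structure.

\begin{example}
Let $B=\ZZ_p[X]/(X^2-p)$, where $X=\left(\begin{smallmatrix}a&b\\c&a'\end{smallmatrix}\right)$, and let $\tau=a+a'$. The relations are $a^2+bc=p$ and $\tau b=\tau c=\tau(a-a')=0$. So $B/\tau$ defines a flat quadric, and the ideal $\tau B\simeq\ZZ_p[a]/(a^2-p)$ accounts for the two scalar solutions. The special fibre is a cone with an embedded point of length two. If one imposes the characteristic polynomial $(t-\sqrt p)^2$, the generic fibre becomes a point, while the special fibre still contains the cone.
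\end{example}

We now state the consequences for Dieudonn\'e theory.

\begin{theorem}[Section \ref{secBT}]\label{thmBT}
Let $F/\QQ_p$ be finite, and let $G_0$ be a $p$-divisible group with an $\cO_F$-action over a perfect field $k$ of characteristic $p$. The universal deformation ring of $G_0$ with its action is $p$-torsion free and reduced. Every deformation over an Artin local ring $A$ lifts along some surjection $B\to A$, where $B$ is a reduced, finite flat, local $W(k)$-algebra.
\end{theorem}

Next, let $K/\QQ_p$ be a finite extension with ramification index $e$. Let $A$ be a local $\ZZ_p$-algebra of finite cardinality.

\begin{theorem}[Section \ref{secBK}]\label{thmBK}
Let $\fM$ be a Breuil--Kisin module for $K$ of height $\le h$ with coefficients in $A$. There are a finite flat local $\ZZ_p$-algebra $B$, a surjection $B\to A$, and a Breuil--Kisin module $\fM_B$ of height $\le h$ with coefficients in $B$, such that $\fM_B\otimes_BA\simeq\fM$. If $h=1$, one can take $B$ reduced.
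\end{theorem}

There is no restriction here on $p$, $e$, $h$ or the rank. Recall that a representation $\rho:\Gal_K\to\GL_n(A)$ is \emph{finite flat} if the Galois module $A^n$ is the generic fibre of a finite flat group scheme over $\cO_K$. The finite flat lifts of a finite flat representation $\bar\rho$ over a finite field are classified by Ramakrishna's framed deformation ring $R^{\mathrm{fl}}_{\bar\rho}$ \cite{Ram}.

\begin{theorem}[Section \ref{secBK}]\label{thmGal}
Assume that $e<p-1$, and let $\rho:\Gal_K\to\GL_n(A)$ be finite flat. There are a reduced, finite flat, local $\ZZ_p$-algebra $B$, a surjection $B\to A$, and a lift $\rho_B:\Gal_K\to\GL_n(B)$ of $\rho$, such that $B^n$ is the Tate module of a $p$-divisible group over $\cO_K$. Consequently, every ring $R^{\mathrm{fl}}_{\bar\rho}$ is $p$-torsion free and reduced.
\end{theorem}

In this range, therefore, the Zariski closure of the Barsotti--Tate points in a deformation space represents the finite flat deformation problem exactly. The theorem is false for $K=\QQ_p(\zeta_p)$ with $p$ odd, where $e=p-1$ (Example \ref{sharp}).

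\begin{remark}
The closest earlier result is the theorem of Muthiah--Weekes--Yacobi \cite{MWY} that the equations $X^d=0$ and $\det(t-X)=t^r$ together define a reduced scheme. It was conjectured in \cite{PR03}, and Weyman \cite{Wey} had proved it in characteristic zero and for $d=2$. It gives flatness of the naive local model when the entries of $\mu$ differ by at most one. The Hilbert--Blumenthal case goes back to Deligne--Pappas \cite{DP}. These results concern the reduced special fibre of $\Mod_f^{n,r}$, whereas Theorem \ref{main} is a statement about its nilpotent functions. We do not use them in the proof.

The link between local models and flat deformation rings is due to Kisin \cite{Ki09} and Pappas--Rapoport \cite{PR09}, and our deductions from Theorem \ref{main} follow their methods and those of \cite{DP}, \cite{RZ}. For $e=1$, Theorem \ref{thmGal} is known by Fontaine--Laffaille theory (cf.~\cite{Ram}). We do not treat polarizations or non-maximal parahoric levels.
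\end{remark}

\begin{remark}
Let us describe the proof. One must bound the Hilbert polynomial of $\Mod_{t^d}^{n,r}$ from above. As in skew Howe duality, its sections of degree $m$ form a quotient of the coinvariants of $\SL_m(\kappa[t]/t^d)$ in an exterior algebra. The dual space consists of sections of a vector bundle on a nilpotent orbit of $\GL_{dm}$. This exchanges a question about a nonreduced scheme for a question about poles on a smooth variety. We filter the bundle by line bundles, and show that the leading term of any section extends to a section of a specific \emph{dominant} line bundle on the resolution of the orbit closure. That reduces to a length computation on a surface singularity of type $A_{d-1}$. A vanishing theorem then counts the leading terms.

For $\GL_m$ in place of $\SL_m$, in characteristic zero, the analogous bound is the constancy of multiplicities along a sheet, due to Borho--Kraft \cite{BoK}. The comparison in Lemma \ref{count} follows Brylinski \cite{Bry}. Our filtration was suggested by Ginzburg's argument in \cite{Gin} and by the $k$-split polynomials of Lapointe--Morse \cite{LM}. Its combinatorics is Andrews's Durfee dissection \cite{And}.
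\end{remark}

\subsection{Notations and conventions}
\begin{enumerate}
\item Rings are commutative, and finite flat group schemes are commutative of $p$-power order. We write $\ell(-)$ for the length of a module, and $\NN=\{0,1,2,\dots\}$.

\item For $\mu\in\ZZ^d$, put $|\mu|=\sum\mu_i$ and $\|\mu\|^2=\sum\mu_i^2$. We call $\mu$ \emph{dominant} if $\mu_1\ge\dots\ge\mu_d$. We let $\omega_a=(1^a,0^{d-a})$, and we let $\alpha_i$ be the vector with $1$ in position $i$, with $-1$ in position $i+1$, and with zeros elsewhere.

\item Representations of algebraic groups are rational. A \emph{Weyl filtration} is a filtration by Weyl modules, and a \emph{good filtration} is a filtration by their duals. If $T$ has the former and $T'$ has the latter, then $\Ext^i(T,T')=0$ for $i>0$. If both are finite dimensional, $\dim\Hom(T,T')$ is then computed from their characters as in characteristic zero. Tensor products of exterior powers of the standard representation of $\GL_N$ have Weyl filtrations. See \cite[II.4]{Jan}.
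\end{enumerate}

\section{Invariants of special linear groups over truncated polynomial rings}\label{secinv}

This section contains the main estimate, Theorem \ref{bound}. The following notation is in force throughout it.

\begin{notation}
Let $\kappa$ be an algebraically closed field of characteristic $p$, and let $d,m,r\ge1$. Put
\[
D=\kappa[t]/t^d,\qquad V=D^m,\qquad V^i=t^iV,\qquad \bG=\GL_\kappa(V).
\]
Let $P\subset\bG$ be the stabilizer of the flag $V^\bullet$. Let $L\simeq(\GL_m)^d$ be its Levi subgroup preserving the summands $t^i\kappa^m$, and let
\[
\fu=\{X\in\mathrm{End}_\kappa(V): XV^{i}\subset V^{i+1}\text{ for all }i\}.
\]
For $\mu\in\ZZ^d$, let $\chi_\mu$ be the character $\prod_{i=1}^d\det(V^{i-1}/V^i)^{\mu_i}$ of $P$.

The centralizer of $t\in\fu$ is the smooth group $Z=\GL_m(D)\subset P$. Let $\varepsilon:Z\to\mathbb G_m$ be the reduction of $\det_D$ modulo $t$. Then $\chi_\mu|_Z=\varepsilon^{|\mu|}$.
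\end{notation}

\begin{theorem}\label{bound}
Let $T$ be a finite dimensional polynomial representation of $\bG$, homogeneous of degree $mr$, which has a Weyl filtration. Then
\[
\dim\Hom_{\SL_m(D)}(T,\kappa)\ \le\sum_{\mu\in\NN^d,\ |\mu|=r}\dim\Hom_L(T,\chi_\mu).
\]
\end{theorem}

\subsection{Line bundles on cotangent bundles of flag varieties}
Let $\cY=\bG\times^P\fu$ be the cotangent bundle of $\bG/P$. Its points are pairs consisting of a flag and an endomorphism $X$ that shifts it. The character $\chi_\mu$ defines a line bundle $\cL_\mu$ on $\cY$, which is globally generated when $\mu$ is dominant. We use three known results.
\begin{enumerate}
\item[(a)] (Kumar--Lauritzen--Thomsen \cite{KLT}; see \cite[\S5.1]{BK}.) Trivialize the canonical bundle of $\cY$ by an invariant volume form. Let $\sigma$ be the product of the leading principal minors of $1+X$, so that $\sigma^{p-1}$ is the extreme matrix coefficient of the Steinberg module evaluated at $1+X$. Up to a scalar, the component of $\sigma^{p-1}$ of degree $(p-1)\dim\fu$ in $X$ is a Frobenius splitting of $\cY$.

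\item[(b)] (Mathieu \cite{Mat}; see \cite[Thm.~4.2.13]{BK}.) Call a Frobenius splitting of a $\bG$-variety \emph{canonical} if it is invariant under the diagonal torus, and its translate by each simple root subgroup $x_\alpha(s)$ is a polynomial of degree $<p$ in $s$. If there is a canonical splitting, the global sections of every equivariant line bundle have a good filtration.

\item[(c)] (Mehta--van der Kallen \cite[\S4]{MvdK}.) The structure sheaf of the cotangent bundle of any partial flag variety of a general linear group has no higher cohomology.
\end{enumerate}
The vanishing in the next proposition also appears in \cite{Tan}. We include a proof.

\begin{proposition}\label{vanishing}
If $\lambda$ is dominant, then $H^i(\cY,\cL_\lambda)=0$ for $i>0$, and $H^0(\cY,\cL_\lambda)$ has a good filtration.
\end{proposition}

\begin{proof}
Conjugation by the $j$-th simple root subgroup fixes all leading principal minors except the $j$-th, which it changes by a term linear in $s$. So the splitting in (a) is canonical, and (b) gives the good filtration.

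Choose a parabolic $P'\supset P$ such that $\cL_\lambda$ is pulled back from an ample bundle on $\bG/P'$. Consider the proper map $\pi:\cY\to\bG/P'\times\mathrm{End}_\kappa(V)$. The fibration $\cY\to\bG/P'$ is Zariski locally trivial, and its fibre is the product of an affine space with cotangent bundles of partial flag varieties. Hence $R^i\pi_*\cO=0$ for $i>0$, by (c). Serre vanishing for $\pi_*\cO$ now gives $H^i(\cY,\cL_\lambda^{\otimes p^j})=0$ for $i>0$ and large $j$. By (a), $H^i(\cY,\cL_\lambda)$ injects into this group.
\end{proof}

\begin{construction}\label{regular}
For $1\le i<d$ and $X\in\fu$, let $\delta_i(X)$ be the determinant of the map $V^{i-1}/V^i\to V^i/V^{i+1}$ induced by $X$, normalized so that $\delta_i(t)=1$. Its zero locus $\Delta_i\subset\fu$ is an irreducible divisor. If no $\delta_i$ vanishes at $X$, then $X$ makes $V$ a free $D$-module with $V^i=X^iV$. So the complement of $\bigcup\Delta_i$ is the orbit of $t$, which is isomorphic to $P/Z$.

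Let $T$ be a finite dimensional representation of $\bG$, let $c\in\Hom_Z(T,\varepsilon^r)$, and let $|\mu|=r$. The formula
\[
c_\mu(gtg^{-1})=\chi_\mu(g)\,c\circ g^{-1}\qquad(g\in P)
\]
defines a $P$-equivariant morphism from this orbit to $\Hom(T,\chi_\mu)$. We say that $c$ is \emph{$\mu$-regular} if $c_\mu$ extends to $\fu$, that is, if it has no pole along any $\Delta_i$.
\end{construction}

\begin{lemma}\label{count}
Suppose that $T$ has a Weyl filtration and that $\lambda$ is dominant with $|\lambda|=r$. The $\lambda$-regular elements of $\Hom_Z(T,\varepsilon^r)$ form a space of dimension $\dim\Hom_L(T,\chi_\lambda)$.
\end{lemma}

\begin{proof}
Put $N=\Hom(T,\chi_\lambda)$. Evaluation at $t$ identifies $H^0(P,N\otimes\kappa[\fu])$ with the space in question. By Proposition \ref{vanishing} and Frobenius reciprocity,
\[
H^1(P,N\otimes\kappa[\fu])=\Ext^1_{\bG}(T,H^0(\cY,\cL_\lambda))=0.
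\]
Choose $z\in\mathrm{End}_\kappa(V)$ acting on the summands $t^i\kappa^m$ by distinct scalars. The affine space $z+\fu$ is stable under $P$ and isomorphic to $P/L$. Its coordinate ring is filtered by degree, with associated graded $P$-module $\kappa[\fu]$. The vanishing of $H^1$ in every degree gives
\[
\dim H^0(P,N\otimes\kappa[\fu])=\dim H^0(P,N\otimes\kappa[P/L])=\dim N^L.\qedhere
\]
\end{proof}

\subsection{Durfee squares and a filtration on symmetric powers}
The group $D^\times$ acts on $D$ by multiplication, and hence on $\Sym^r_\kappa D$. In this subsection we construct a stable flag in $\Sym^rD$ and attach a dominant weight to each of its steps.

\begin{notation}
Put $x_i=t^{i-1}\in D$ for $i\ge1$, so that $x_i=0$ for $i>d$. Let $\Pi$ be the set of sequences $\beta$ with $d\ge\beta_1\ge\dots\ge\beta_r\ge1$. The monomials $x_\beta=x_{\beta_1}\cdots x_{\beta_r}$ for $\beta\in\Pi$ form a basis of $\Sym^rD$.

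Write $\beta'\prec\beta$ if $|\beta'|>|\beta|$, or if $|\beta'|=|\beta|$ and $\beta'$ is lexicographically larger than $\beta$. This is a total order. Let $F_\beta$ be the span of the $x_{\beta'}$ with $\beta'\preceq\beta$, and define $F_{\prec\beta}$ similarly. These subspaces are stable under the Borel subgroup of $\GL_\kappa(D)$ fixing the flag $t^iD$, and in particular under $D^\times$. That Borel subgroup acts on $F_\beta/F_{\prec\beta}$ through the weight $w(\beta)\in\NN^d$ given by
\[
w(\beta)_i=\#\{j:\beta_j=i\}.
\]
The map $w$ is a bijection from $\Pi$ to $\{\mu\in\NN^d:|\mu|=r\}$.
\end{notation}

\begin{construction}[Durfee dissection]\label{durfee}
For $\beta\in\Pi$, let $a_1$ be the largest index $a$ with $\beta_a\ge a$. The first \emph{block} of $\beta$ is $(\beta_1,\dots,\beta_{a_1})$. Remove it and repeat with the remaining sequence. This cuts $\beta$ into blocks of lengths $a_1\ge\dots\ge a_s\ge1$. We set
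\[
\lambda(\beta)=\omega_{a_1}+\dots+\omega_{a_s}.
\]
This weight is dominant, and $|\lambda(\beta)|=r$.
\end{construction}

\begin{lemma}[{cf.~\cite{And}}]\label{comb}
The weights $\lambda(\beta)$ for $\beta\in\Pi$, counted with multiplicity, are the dominant rearrangements of the weights $w(\beta)$ for $\beta\in\Pi$.
\end{lemma}

\begin{proof}
Fix $d=a_0\ge a_1\ge\dots\ge a_s\ge1$ with $a_1+\dots+a_s=r$. A sequence $\beta$ has these block lengths exactly when, for each $j$, its $j$-th segment is a weakly decreasing sequence of $a_j$ integers in $[a_j,a_{j-1}]$. The number of such $\beta$ is $\prod_j\binom{a_{j-1}}{a_j}$.

A rearrangement $\mu$ of $\sum_j\omega_{a_j}$ is determined by the nested sets $\{i:\mu_i\ge j\}$, which have sizes $a_j$. The number of these is the same product.
\end{proof}

For $1\le a\le d$, call the projection $\wedge^aD\to\wedge^a(D/t^a)\simeq\kappa$ the \emph{top functional}. It extracts the coefficient of $x_1\wedge\dots\wedge x_a$.

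\begin{lemma}\label{JT}
Let $\beta\in\Pi$ have block lengths $a_1,\dots,a_s$. There is a $D^\times$-equivariant map
\[
\Psi_\beta:\wedge^{a_1}D\otimes\dots\otimes\wedge^{a_s}D\longrightarrow F_\beta
\]
whose $x_\beta$-coefficient is the tensor product of the top functionals.
\end{lemma}

\begin{proof}
A block $\gamma=(\gamma_1,\dots,\gamma_a)$ satisfies $\gamma_i\ge a\ge i$. So we may define
\[
\psi_\gamma:\wedge^aD\to\Sym^aD,\qquad y_1\wedge\dots\wedge y_a\mapsto\det\big(t^{\gamma_i-i}y_j\big)_{i,j},
\]
where the entries lie in $D$ and the determinant is taken in the ring $\Sym_\kappa D$. This map is $D^\times$-equivariant. Let $\Psi_\beta$ be the product of the $\psi_\gamma$ over the blocks of $\beta$.

We have $\psi_\gamma(x_1\wedge\dots\wedge x_a)=\det(x_{\gamma_i-i+j})$. For a permutation $\pi\neq1$, the partial sums of $(\gamma_i-i+\pi(i))_i$ are at least those of $\gamma$, and one of them is larger. This property survives concatenating the blocks and sorting in decreasing order. Hence $\Psi_\beta$ sends the tensor product of the vectors $x_1\wedge\dots\wedge x_{a_j}$ into $x_\beta+F_{\prec\beta}$.

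Every other tensor product of basis wedges has a larger sum of indices. It is therefore sent to a combination of monomials $x_{\beta'}$ with $|\beta'|>|\beta|$.
\end{proof}

\subsection{Leading coefficients near the subregular orbit}
We let $Z$ act on $\Sym^rD$ through $\det_D:Z\to D^\times$. It then acts on each $F_\beta/F_{\prec\beta}$ by $\varepsilon^r$. The following statement is the heart of the paper.

\begin{proposition}\label{leading}
Let $T$ be any finite dimensional representation of $\bG$, and let $\Phi:T\to F_\beta$ be $Z$-equivariant. Then the $x_\beta$-coefficient $c\in\Hom_Z(T,\varepsilon^r)$ of $\Phi$ is $\lambda(\beta)$-regular.
\end{proposition}

There is nothing to prove if $d=1$, so assume that $d\ge2$. In the rest of this subsection we treat the case $m=1$. Thus $V=D$, the group $P$ is a Borel subgroup, and $\cY\to\cN$ is the Springer resolution of the nilpotent cone of $\GL_d$.

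\begin{construction}\label{spread}
The subspaces $F_\beta$ define subbundles $\cF_\beta$ of the trivial bundle $\Sym^rV\otimes\cO_\cY$, with $\cF_\beta/\cF_{\prec\beta}=\cL_{w(\beta)}$.

Let $\Phi:T\to F_\beta$ be $Z$-equivariant. The rule $gtg^{-1}\mapsto g\Phi g^{-1}$ defines a morphism from the regular orbit $\bG/Z$ to $\Hom(T,\Sym^rV)$. It extends to $\cN$, because $\cN$ is normal and the complement of this orbit has codimension two. Pulling back to $\cY$ gives a map $T\otimes\cO_\cY\to\Sym^rV\otimes\cO_\cY$. It lands in $\cF_\beta$, since it does so over the regular orbit. We obtain
\[
T\longrightarrow H^0(\cY,\cF_\beta)\longrightarrow H^0(\cY,\cL_{w(\beta)}).
\]
On the fibre $\fu\subset\cY$, this composite is the map $c_{w(\beta)}$ of Construction \ref{regular}.

The function $\delta_i$ extends to an invariant section of $\cL_{-\alpha_i}$, and so gives inclusions $\cL_{\mu+\alpha_i}\subset\cL_\mu$. We use these to identify all the $\cL_\mu$ with $|\mu|=r$ over the regular orbit. Since $c_\mu=\delta_ic_{\mu+\alpha_i}$, the functional $c$ is $\mu$-regular if the sections just constructed are regular as sections of $\cL_\mu$.
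\end{construction}

\begin{notation}
Let $\Lambda$ be the two dimensional local ring of $\cN$ at the generic point of the subregular orbit, and put $Y=\cY\times_\cN\Spec\Lambda$. This is the usual resolution of a singularity of type $A_{d-1}$. The irreducible divisor $\delta_i=0$ of $\cY$ meets $Y$ in a projective line $C_i$ over the residue field of $\Lambda$, along which only $V^i$ varies. The lines $C_1,\dots,C_{d-1}$ form a chain $C$, which is the reduced closed fibre. For each $\mu$ there is an exact sequence
\begin{equation}\label{step}
0\to\cL_{\mu+\alpha_i}\to\cL_\mu\to\cO_{C_i}(\mu_i-\mu_{i+1})\to0 .
\end{equation}
For a coherent sheaf on $Y$, the group $H^2$ vanishes and $H^1$ has finite length, which we denote by $h^1$.
\end{notation}

The next lemma is standard for rational surface singularities (cf.~\cite{Lip}).

\begin{lemma}\label{surface}
We have $H^1(Y,\cL_\lambda)=0$ for dominant $\lambda$. If $\lambda=\omega_{a_1}+\dots+\omega_{a_s}$, then the $\Lambda$-module $H^0(Y,\cL_\lambda)$ is generated by the image of $\wedge^{a_1}V\otimes\dots\otimes\wedge^{a_s}V$.
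\end{lemma}

\begin{proof}
Let $\mathcal E$ be $\cO_Y$ or $\cL_{-\omega_a}$. It has degree zero on every $C_i$, except for degree $-1$ on at most one. So $H^1(C,\mathcal E|_C)=0$. The bundle $\cO(-C)=\cL_{(1,0,\dots,0,-1)}$ is globally generated, so $H^1(C,\mathcal E(-jC)|_C)=0$ for all $j\ge0$. By the theorem on formal functions, $H^1(Y,\mathcal E)=0$. It follows that $H^1(Y,\mathcal E\otimes\cL_\lambda)=0$ for dominant $\lambda$, since $\cL_\lambda$ is globally generated. This includes the first assertion.

The bundle $\cL_{\omega_a}$ is generated by $\wedge^aV$. Two general elements of $\wedge^aV$ have no common zero on $C$, and hence none on $Y$. They give an exact sequence
\[
0\to\cL_{\lambda-\omega_a}\to\cL_\lambda^{\oplus2}\to\cL_{\lambda+\omega_a}\to0 .
\]
For dominant $\lambda$, the second map is surjective on global sections by the first paragraph. Induction on $s$, starting from $H^0(Y,\cO)=\Lambda$, proves the second assertion.
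\end{proof}

\begin{lemma}\label{image}
For each $\beta\in\Pi$, we have $\cL_{\lambda(\beta)}\subset\cL_{w(\beta)}$. The image $I_\beta$ of $H^0(Y,\cF_\beta)$ in $H^0(Y,\cL_{w(\beta)})$ is equal to $H^0(Y,\cL_{\lambda(\beta)})$.
\end{lemma}

\begin{proof}
Apply Construction \ref{spread} to the map $\Psi_\beta$ of Lemma \ref{JT}. Its leading coefficient is the product of the top functionals, which is a $P$-equivariant map to $\chi_{\lambda(\beta)}$. So the resulting sections of $\cL_{w(\beta)}$ are the tautological generators of $\cL_{\lambda(\beta)}$ coming from $\bigotimes_j\wedge^{a_j}V$. This proves that $\cL_{\lambda(\beta)}\subset\cL_{w(\beta)}$, that is, $\lambda(\beta)-w(\beta)\in\sum_i\NN\alpha_i$. By Lemma \ref{surface}, it also proves that
\begin{equation}\label{lower}
I_\beta\supset H^0(Y,\cL_{\lambda(\beta)}).
\end{equation}

To obtain equality, we sum colengths over all $\beta$. First, there are exact sequences
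\[
0\to H^0(\cL_{w(\beta)})/I_\beta\to H^1(\cF_{\prec\beta})\to H^1(\cF_\beta)\to H^1(\cL_{w(\beta)})\to0 .
\]
The filtration starts at zero and ends at a trivial bundle, whose $H^1$ vanishes. Therefore
\begin{equation}\label{sum1}
\sum_\beta\ell\big(H^0(\cL_{w(\beta)})/I_\beta\big)=\sum_\beta h^1(\cL_{w(\beta)}).
\end{equation}

Second, the last term of \eqref{step} has Euler characteristic
\[
\mu_i-\mu_{i+1}+1=\tfrac12\big(\|\mu+\alpha_i\|^2-\|\mu\|^2\big).
\]
Pass from $w(\beta)$ to $\lambda(\beta)$ by adding one $\alpha_i$ at a time. Since $H^1(\cL_{\lambda(\beta)})=0$, we find
\[
\ell\big(H^0(\cL_{w(\beta)})/H^0(\cL_{\lambda(\beta)})\big)-h^1(\cL_{w(\beta)})
=\tfrac12\big(\|\lambda(\beta)\|^2-\|w(\beta)\|^2\big).
\]
By Lemma \ref{comb}, the right hand side sums to zero over $\Pi$. Comparing with \eqref{sum1}, we see that the two sides of \eqref{lower} have the same total colength. So \eqref{lower} is an equality for every $\beta$.
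\end{proof}

\begin{proof}[Proof of Proposition \ref{leading} for $m=1$]
The sections of Construction \ref{spread} restrict on $Y$ to elements of $I_\beta$. By Lemma \ref{image}, they are regular on $Y$ as sections of $\cL_{\lambda(\beta)}$. Since $Y$ contains the generic point of each divisor $\delta_i=0$, they are regular on $\cY$.
\end{proof}

\subsection{The bound on invariants}
We now allow any $m$.

\begin{proof}[Proof of Proposition \ref{leading}]
Write $V=D\oplus D^{m-1}$, and use the subscript $1$ for the objects attached to the first summand. We have an inclusion $\bG_1\subset\bG$ and a map $\iota:\fu_1\to\fu$ given by $X\mapsto X\oplus t$. The pullback of $\delta_i$ along $\iota$ is the corresponding function on $\fu_1$. The map $\Phi$ is equivariant for $Z_1=D^\times$. Put $\lambda=\lambda(\beta)$. By the case $m=1$, applied to $T|_{\bG_1}$, the rational map $c_\lambda\circ\iota$ is regular on $\fu_1$.

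We claim that a general point $X\in\Delta_i$ is $P$-conjugate to a point of $\iota(\fu_1)$. At such a point, the $i$-th graded map of $X$ has corank one and the others are invertible. So $X^{d-1}$ has rank $m-1$. View $V$ as a $D$-module through $X$. It contains a free submodule $V''$ of rank $m-1$. As $D$ is self-injective, there is a decomposition of $D$-modules $V=V'\oplus V''$. The space $V^j$ is killed by $X^{d-j}$, so its projection to $V''$ lies in $X^jV''\subset V^j$. Thus
\[
V^j=(V^j\cap V')\oplus X^jV''\qquad\text{and}\qquad\dim(V^j\cap V')=d-j .
\]
Choose an isomorphism $V'\simeq D$ of flagged vector spaces and a $D$-linear isomorphism $V''\simeq D^{m-1}$. Together they give an element of $P$ that conjugates $X$ into $\iota(\fu_1)$, as claimed.

We may assume that $c\neq0$. Choose integers $b_j$ such that $c'=\prod_j\delta_j^{b_j}\cdot c_\lambda$ is regular on $\fu$ and does not vanish identically on any $\Delta_j$. The nonvanishing locus of $c'$ is stable under $P$. By the claim, $c'\circ\iota$ does not vanish identically on the irreducible divisor $\iota^{-1}(\Delta_i)$. Since $c_\lambda\circ\iota$ is regular, this forces $b_i\le0$. Hence $c_\lambda$ is regular.
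\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
Let $\phi:T\to\kappa$ be invariant under $\SL_m(D)$. For $v\in T$ and $a\in D^\times$, put
\[
\Phi(v)(a)=\phi\big(\mathrm{diag}(a,1,\dots,1)\,v\big).
\]
Because $T$ is a polynomial representation, $\Phi(v)$ extends to a polynomial function on $D$. The invariance of $\phi$ gives $\Phi(gv)(a)=\Phi(v)(a\det_Dg)$ for $g\in Z$. Taking $g\in\kappa^\times$ shows that $\Phi(v)$ is homogeneous of degree $r$.

The $\kappa$-linear dual of $D$ is isomorphic to $D$ as a $D$-module. So $\Phi$ is a $Z$-equivariant map $T\to\Sym^rD$, and it determines $\phi$ by evaluation at $a=1$. It is therefore enough to bound $\dim\Hom_Z(T,\Sym^rD)$.

Filter this space by the subspaces $\Hom_Z(T,F_\beta)$. By Proposition \ref{leading}, the graded piece indexed by $\beta$ embeds in the space of $\lambda(\beta)$-regular functionals. Lemma \ref{count} gives
\[
\dim\Hom_Z(T,\Sym^rD)\le\sum_{\beta\in\Pi}\dim\Hom_L(T,\chi_{\lambda(\beta)}).
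\]
The normalizer of $L$ in $\bG$ realizes every permutation of the $d$ factors of $L$. Hence $\dim\Hom_L(T,\chi_\mu)$ is unchanged by rearranging $\mu$, and Lemma \ref{comb} completes the proof.
\end{proof}

\section{Flatness and lifting in Dieudonn\'e theory}

In this section we deduce Theorem \ref{main} from Theorem \ref{bound}. We then apply it to $p$-divisible groups, Breuil--Kisin modules and Galois representations.

\subsection{Flatness of naive local models}
Let $\cQ$ be the universal quotient on $\Mod_f^{n,r}$, and let $\cO(1)=\det\cQ$ be the Pl\"ucker bundle. Let $g_j(m)$ be the Hilbert polynomial of the Grassmannian of rank $j$ quotients of an $n$-dimensional space, with $g_j=0$ for $j>n$. Put
\[
H_{d,r}(m)=\sum_{\mu\in\NN^d,\ |\mu|=r}\ \prod_{i=1}^dg_{\mu_i}(m).
\]
We compare polynomials by their values at large $m$.

\begin{proposition}\label{hilb}
Let $\kappa$ be an algebraically closed field, and let $f\in\kappa[t]$ be monic of degree $d$. If $f$ is separable, the Hilbert polynomial of $\Mod_f^{n,r}$ is $H_{d,r}$. If $\kappa$ has positive characteristic, it is at most $H_{d,r}$ for every $f$.
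\end{proposition}

\begin{proof}
If $f=f_1f_2$ with coprime factors, then
\[
\Mod_f^{n,r}=\coprod_{r_1+r_2=r}\Mod_{f_1}^{n,r_1}\times\Mod_{f_2}^{n,r_2},
\]
compatibly with $\cO(1)$. This proves the first assertion. It also reduces the second, after translating $t$, to the case $f=t^d$ and $r\ge1$.

We use the notation of Section \ref{secinv} and write $\Mod=\Mod_{t^d}^{n,r}$. The sum of $m$ copies of the universal quotient is a surjection $V^{\oplus n}\otimes\cO_{\Mod}\to\cQ^{\oplus m}$. It induces a map
\[
q:\ T:=\wedge^{mr}(V^{\oplus n})\longrightarrow H^0\big(\Mod,\det(\cQ^{\oplus m})\big)=H^0(\Mod,\cO(m)).
\]
The image of $q$ contains all products of $m$ Pl\"ucker coordinates, so $q$ is surjective for large $m$.

The group $\GL_m(D)$ acts compatibly on $V^{\oplus n}$ and on $\cQ^{\oplus m}$. Elementary matrices act trivially on $\det(\cQ^{\oplus m})$, and they generate $\SL_m(D)$ because $D$ is local. So $q$ is invariant under $\SL_m(D)$. The representation $T$ is a direct sum of tensor products of exterior powers of $V$. Hence Theorem \ref{bound} applies, and for large $m$ it gives
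\[
\dim H^0(\Mod,\cO(m))\le\sum_{\mu\in\NN^d,\ |\mu|=r}\dim\Hom_L(T,\chi_\mu).
\]

Finally, with $U=\kappa^m$, we have
\[
\Hom_L(T,\chi_\mu)=\bigotimes_{i=1}^d\Hom_{\GL(U)}\big(\wedge^{m\mu_i}(U^{\oplus n}),{\det}^{\mu_i}\big).
\]
The dimension of the $i$-th factor can be computed from characters. By the dual Cauchy identity, it is the dimension of the Schur module of $\GL_n$ for the partition with $\mu_i$ parts equal to $m$. This dimension is $g_{\mu_i}(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By base change, we may assume that $R=\ZZ[c_1,\dots,c_d]$ and that $f$ is the universal monic polynomial. The Hilbert polynomial of a fibre can only increase under specialization. By Proposition \ref{hilb}, it equals $H_{d,r}$ at the generic point. It is at most $H_{d,r}$ at every closed point, since closed points have finite residue fields. So it is constant. A projective scheme over an integral noetherian base with constant Hilbert polynomial is flat \cite[III.9.9]{Har}.
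\end{proof}

\begin{remark}\label{reduced}
Suppose that $R$ is a domain and that $f$ is separable over its fraction field. The generic fibre of $\Mod_f^{n,r}$ is then smooth, and it is schematically dense by Theorem \ref{main}. So $\Mod_f^{n,r}$ is reduced. In the case $\ZZ_p[t]/f=\cO_F$, it follows that over the integers of a Galois closure of $F$, the scheme $\Mod_f^{n,r}$ is the scheme theoretic union of the flat local models of all signatures with sum $r$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{matrices}]
Take $n=r$, and consider the open subscheme of $\Mod_f^{r,r}$ on which the $r$ standard generators map to a basis of $\cQ$. A point of it is the same as a matrix $X$, giving the action of $t$, such that $f(X)=0$. Now apply Theorem \ref{main} and Remark \ref{reduced}. For the last assertion, take $f=t^N-1$.
\end{proof}

Flatness yields lifts through the following standard argument.

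\begin{lemma}\label{lift}
Let $S$ be a $p$-torsion free complete noetherian local ring with perfect residue field $k$ of characteristic $p$. Let $S\to A$ be a local map to an Artin local ring with the same residue field. It factors as $S\to B\to A$, where $B$ is a finite flat local $W(k)$-algebra and $B\to A$ is surjective. If $S$ is reduced, one can take $B$ reduced.
\end{lemma}

\begin{proof}
After adjoining power series variables, we may assume that $S\to A$ is surjective. For a maximal ideal $\mathfrak n$ of $S[1/p]$ and $j\ge1$, the image of $S$ in $S[1/p]/\mathfrak n^j$ is $p$-torsion free of dimension one. So it is finite flat over $W(k)$. The kernels of these maps have zero intersection. If $S$ is reduced, the kernels with $j=1$ already have zero intersection, because $S[1/p]$ is Jacobson.

By Chevalley's lemma, some finite intersection $I$ of these kernels is contained in the open ideal $\ker(S\to A)$. Take $B=S/I$.
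\end{proof}

\subsection{$p$-divisible groups with endomorphisms}\label{secBT}

\begin{proof}[Proof of Theorem \ref{thmBT}]
Write $\cO_F=\ZZ_p[t]/f$, and let $S$ be the deformation ring. Let $\mathbb D$ denote the covariant Dieudonn\'e crystal. The Dieudonn\'e module of $G_0$ is torsion free over $\cO_F\otimes_{\ZZ_p}W(k)$. This ring is a product of discrete valuation rings, whose factors are permuted transitively by Frobenius. So the module is free, say of rank $n$.

Fix an isomorphism $\theta_0:(\cO_F\otimes k)^n\simeq\mathbb D(G_0)(k)$. The quotient $\mathrm{Lie}(G_0)$ defines a $k$-point of $\Mod_f^{n,r}\otimes W(k)$, where $r=\dim G_0$. Let $S'$ be the completed local ring at this point. It is $p$-torsion free by Theorem \ref{main}, and reduced by Remark \ref{reduced} and excellence.

Let $\widetilde S$ pro-represent the functor of pairs $(G,\theta)$, where $G$ is a deformation over $A$ and $\theta:(\cO_F\otimes A)^n\simeq\mathbb D(G)(A)$ is an $\cO_F\otimes A$-linear lift of $\theta_0$. Then $\widetilde S$ is a power series ring over $S$. The quotient $\mathrm{Lie}(G)$ defines a map $S'\to\widetilde S$.

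This map is formally smooth. Indeed, let $A'\to A$ be a square zero extension, with trivial divided powers, and suppose that the quotient has been lifted to $A'$. Lift $\theta$ to a basis of $\mathbb D(G)(A')$. We obtain an $\cO_F$-stable lift of the Hodge filtration, and hence a lift of $G$ with its action, by Grothendieck--Messing theory \cite[V.1.6]{Mes}.

So $\widetilde S$ is also a power series ring over $S'$. It follows that $S$ is $p$-torsion free and reduced. The assertion about lifts follows from Lemma \ref{lift}.
\end{proof}

\subsection{Breuil--Kisin modules and finite flat Galois representations}\label{secBK}
Let $k$ be the residue field of $K$, and let $E(u)\in W(k)[u]$ be the Eisenstein polynomial of a uniformizer. Put $\fS=W(k)[[u]]$, with the Frobenius lift $\varphi(u)=u^p$. For a finite $\ZZ_p$-algebra $B$, put $\fS_B=\fS\otimes_{\ZZ_p}B$ and extend $\varphi$ linearly over $B$.

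\begin{definition}
Let $h\ge1$. A \emph{Breuil--Kisin module of height $\le h$ with coefficients in $B$} is a finite free $\fS_B$-module $\fM$ with a linear map $\varphi_\fM:\varphi^*\fM\to\fM$ whose cokernel is killed by $E^h$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thmBK}]
The ring $\fS/(p,E^h)=k[u]/u^{eh}$ is generated over $\FF_p$ by $u+\xi$, where $\xi$ is a generator of the extension $k/\FF_p$. By Nakayama's lemma, $\fS/E^h\simeq\ZZ_p[t]/f$ for a monic polynomial $f$.

Choose a basis $\fM=\fS_A^n$, and let $\cQ$ be the cokernel of $\varphi_\fM$. The determinant of $\varphi_\fM$ divides a power of $E$. So $\varphi_\fM$ is injective, and remains so modulo $\fm_A$. Hence $\cQ$ is finite free over $A$, of some rank $r$, and it defines a point of $\Mod_f^{n,r}(A)$.

Let $\FF$ be the residue field of $A$. By Theorem \ref{main}, Lemma \ref{lift} applies to the completed local ring of $\Mod_f^{n,r}\otimes W(\FF)$ at this point. We obtain a surjection $B\to A$ and a $B$-free quotient $\fS_B^n\to\cQ_B$ which lifts $\cQ$ and is killed by $E^h$. If $h=1$, then $f$ is separable over $\QQ_p$, so we can take $B$ reduced.

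Let $N_B$ be the kernel of $\fS_B^n\to\cQ_B$. Since $\cQ_B$ is flat over $B$, the module $N_B\otimes_BA$ is the image of $\varphi_\fM$. Lift the $n$ columns of $\varphi_\fM$ to $N_B$. By Nakayama's lemma, the lifts generate $N_B$. They are the columns of a map $\varphi^*\fS_B^n\to\fS_B^n$ which lifts $\varphi_\fM$ and has cokernel $\cQ_B$. This is the required module $\fM_B$.
\end{proof}

\begin{remark}
Pappas and Rapoport \cite{PR09} present the stack of Breuil--Kisin modules of rank $n$ and height $\le h$ over $\ZZ/p^a$ as a quotient of the scheme of Frobenius matrices. That scheme is a torsor over $\coprod_r\Mod_f^{n,r}\otimes\ZZ/p^a$ under a pro-smooth group. So Theorem \ref{main} also shows that this stack is flat over $\ZZ/p^a$, for every $a$.
\end{remark}

We use the classification over $\cO_K$ in its covariant form (\cite{Ki06} for $p>2$, and \cite{Kim}, \cite{Lau}, \cite{Liu} for $p=2$). It gives an exact equivalence $G\mapsto\fM(G)$ from finite flat group schemes to finite $p$-power torsion $\varphi$-modules over $\fS$ of projective dimension $\le1$ and height $\le1$. Likewise, $p$-divisible groups $\Gamma$ correspond to finite free $\varphi$-modules of height $\le1$, and $\fM(\Gamma[p^a])=\fM(\Gamma)/p^a$. The abelian groups $G(\overline K)$ and $T_p\Gamma$ are recovered by an exact functor from the \'etale $\varphi$-modules obtained by base change to $\fS[1/u]^\wedge_p$.

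\begin{corollary}\label{groupscheme}
Let $K/\QQ_p$ be any finite extension. Let $G$ be a finite flat group scheme over $\cO_K$ with an action of $A$, such that $\fM(G)$ is free over $\fS_A$. There are a reduced, finite flat, local $\ZZ_p$-algebra $B$, a surjection $B\to A$, and a $p$-divisible group $\Gamma$ over $\cO_K$ with an action of $B$, such that $T_p\Gamma$ is free over $B$ and
\[
T_p\Gamma\otimes_BA\simeq G(\overline K)
\]
as $A[\Gal_K]$-modules.
\end{corollary}

\begin{proof}
Let $\fM_B$ be a lift of $\fM(G)$ as in Theorem \ref{thmBK}. It is finite free over $\fS$, so it defines a $p$-divisible group $\Gamma$ with an action of $B$.

For a finite $B$-module $N$, the exact functor above sends the \'etale $\varphi$-module of $\fM_B\otimes_BN$ to $T_p\Gamma\otimes_BN$, as one sees from a presentation of $N$. As $\fM_B$ is flat over $B$, so is $T_p\Gamma$, and it is therefore free.

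If $p^a$ kills $A$, the map $\fM_B/p^a\to\fM(G)$ comes from a $B$-linear homomorphism $\Gamma[p^a]\to G$. This induces a Galois equivariant map $T_p\Gamma\otimes_BA\to G(\overline K)$. It is bijective by the case $N=A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmGal}]
Since $e<p-1$, finite flat group schemes over $\cO_K$ form an abelian category, and the generic fibre functor is exact and fully faithful \cite[3.3.6]{Ray}. So $A$ acts on the model $G$ of $\rho$. We check that $\fM(G)$ is free over $\fS_A$ (cf.~\cite[\S2.1]{Ki09}).

For a finite $A$-module $N$, define $G\otimes_AN$ using a presentation of $N$. The functor $N\mapsto G\otimes_AN$ is exact, because $G(\overline K)$ is free over $A$. Since $\fM(G\otimes_AN)=\fM(G)\otimes_AN$, the module $\fM(G)$ is flat over $A$.

Its reduction $\fM(G\otimes_A\FF)$, where $\FF=A/\fm_A$, is free over $k[[u]]$. So it is projective over $\fS_\FF$. Its rank is constant, because $\varphi$ permutes the factors of $\fS_\FF$ transitively and $\varphi_\fM$ is an isomorphism after inverting $u$. Hence the reduction is free, and by flatness so is $\fM(G)$. Corollary \ref{groupscheme} now gives $\rho_B$.

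Let $\fm$ be the maximal ideal of $R^{\mathrm{fl}}_{\bar\rho}$, and apply this to the universal representation over $A=R^{\mathrm{fl}}_{\bar\rho}/\fm^j$. Every finite quotient of $\rho_B$ is finite flat. So the map $R^{\mathrm{fl}}_{\bar\rho}\to A$ factors through the reduced, $p$-torsion free ring $B$. Thus every nilpotent or $p$-torsion element lies in $\bigcap_j\fm^j=0$.
\end{proof}

We finish by showing that the hypothesis $e<p-1$ cannot be weakened to $e\le p-1$.

\begin{example}\label{sharp}
Let $p$ be odd and let $K=\QQ_p(\zeta_p)$. For $y\in\cO_K^\times$, let $c_y:\Gal_K\to\FF_p$ be its Kummer character, and put
\[
\rho_y=1+\epsilon c_y:\Gal_K\to(\FF_p[\epsilon]/\epsilon^2)^\times .
\]
This is finite flat, since it is the generic fibre of the extension of $\ZZ/p$ by $\mu_p$ defined by $y$.

Suppose that $\rho_y$ has a lift $\rho_B$ as in Theorem \ref{thmGal}. Each map $B\to\overline\QQ_p$ gives a residually trivial crystalline character with Hodge--Tate weights $k_\tau\in\{0,1\}$, indexed by the $p-1$ embeddings $\tau$ of $K$. Under local class field theory, its restriction to $\cO_K^\times$ is $\prod_\tau\tau^{k_\tau}$ or the inverse of this, according to the normalization. Evaluating on the $(p-1)$-st roots of unity shows that $p-1$ divides $\sum k_\tau$. So the $k_\tau$ are all equal, and the character is an unramified twist of the trivial or the cyclotomic character.

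As $B$ is reduced, $\rho_B$ factors through $\Gal(K^{\mathrm{ur}}(\mu_{p^\infty})/K)\simeq\widehat\ZZ\times\ZZ_p$. This confines $c_y$ to a two dimensional space. But $\cO_K^\times/(\cO_K^\times)^p$ has dimension $p\ge3$, so some $\rho_y$ has no such lift.
\end{example}

\begin{thebibliography}{MvdK}

\bibitem[And]{And} G.~E.~Andrews, \emph{Partitions and Durfee dissection}, Amer. J. Math. \textbf{101} (1979).

\bibitem[ALB]{ALB} J.~Ansch\"utz and A.-C.~Le Bras, \emph{Prismatic Dieudonn\'e theory}, Forum Math. Pi \textbf{11} (2023).

\bibitem[BoK]{BoK} W.~Borho and H.~Kraft, \emph{\"Uber Bahnen und deren Deformationen bei linearen Aktionen reduktiver Gruppen}, Comment. Math. Helv. \textbf{54} (1979).

\bibitem[BK]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem[Bry]{Bry} R.~K.~Brylinski, \emph{Limits of weight spaces, Lusztig's $q$-analogs, and fiberings of adjoint orbits}, J. Amer. Math. Soc. \textbf{2} (1989).

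\bibitem[DP]{DP} P.~Deligne and G.~Pappas, \emph{Singularit\'es des espaces de modules de Hilbert, en les caract\'eristiques divisant le discriminant}, Compositio Math. \textbf{90} (1994).

\bibitem[GM]{GM} Z.~Gardner and K.~Madapusi, \emph{An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups}, preprint, 2024.

\bibitem[Gin]{Gin} V.~Ginzburg, \emph{Perverse sheaves and $\mathbb C^*$-actions}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[Har]{Har} R.~Hartshorne, \emph{Algebraic geometry}, Springer, 1977.

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[Kim]{Kim} W.~Kim, \emph{The classification of $p$-divisible groups over $2$-adic discrete valuation rings}, Math. Res. Lett. \textbf{19} (2012).

\bibitem[Ki06]{Ki06} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006.

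\bibitem[Ki09]{Ki09} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. \textbf{170} (2009).

\bibitem[KLT]{KLT} S.~Kumar, N.~Lauritzen and J.~F.~Thomsen, \emph{Frobenius splitting of cotangent bundles of flag varieties}, Invent. Math. \textbf{136} (1999).

\bibitem[LM]{LM} L.~Lapointe and J.~Morse, \emph{Schur function analogs for a filtration of the symmetric function space}, J. Combin. Theory Ser. A \textbf{101} (2003).

\bibitem[Lau]{Lau} E.~Lau, \emph{Relations between Dieudonn\'e displays and crystalline Dieudonn\'e theory}, Algebra Number Theory \textbf{8} (2014).

\bibitem[Lip]{Lip} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[Liu]{Liu} T.~Liu, \emph{The correspondence between Barsotti--Tate groups and Kisin modules when $p=2$}, J. Th\'eor. Nombres Bordeaux \textbf{25} (2013).

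\bibitem[MM]{MM} K.~Madapusi and S.~Mondal, \emph{Perfect $F$-gauges and finite flat group schemes}, arXiv:2509.01573.

\bibitem[Mat]{Mat} O.~Mathieu, \emph{Filtrations of $G$-modules}, Ann. Sci. \'Ecole Norm. Sup. \textbf{23} (1990).

\bibitem[MvdK]{MvdK} V.~B.~Mehta and W.~van der Kallen, \emph{A simultaneous Frobenius splitting for closures of conjugacy classes of nilpotent matrices}, Compositio Math. \textbf{84} (1992).

\bibitem[Mes]{Mes} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[Mon]{Mon} S.~Mondal, \emph{Dieudonn\'e theory via classifying stacks and prismatic $F$-gauges}, preprint, 2024.

\bibitem[MWY]{MWY} D.~Muthiah, A.~Weekes and O.~Yacobi, \emph{On a conjecture of Pappas and Rapoport about the standard local model for $\GL_d$}, arXiv:1912.06822.

\bibitem[Pap]{Pap} G.~Pappas, \emph{On the arithmetic moduli schemes of PEL Shimura varieties}, J. Algebraic Geom. \textbf{9} (2000).

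\bibitem[PR03]{PR03} G.~Pappas and M.~Rapoport, \emph{Local models in the ramified case I. The EL-case}, J. Algebraic Geom. \textbf{12} (2003).

\bibitem[PR09]{PR09} G.~Pappas and M.~Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. \textbf{9} (2009).

\bibitem[Ram]{Ram} R.~Ramakrishna, \emph{On a variation of Mazur's deformation functor}, Compositio Math. \textbf{87} (1993).

\bibitem[RZ]{RZ} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton, 1996.

\bibitem[Ray]{Ray} M.~Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France \textbf{102} (1974).

\bibitem[Tan]{Tan} R.~Tange, \emph{A Frobenius splitting and cohomology vanishing for the cotangent bundles of the flag varieties of $\GL_n$}, preprint.

\bibitem[Wey]{Wey} J.~Weyman, \emph{Two results on equations of nilpotent orbits}, J. Algebraic Geom. \textbf{11} (2002).

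\end{thebibliography}

\end{document}
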